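# The two maximal decidable extensions of modal logic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two families of decidable first-order fragments extend modal logic. One leads to two-variable logic with counting, and the other to clique-guarded negation logic. We prove that over unary and binary relations there is no third. Consider any fragment with equality that is closed under subformulae, the two-way modal operators, relativisation of a quantifier, and interpretation in finitely many copies of a model. Its satisfiability problem is decidable if and only if it is contained in one of the two logics, up to naming finitely many elements. No assumption is made on the number of variables or the quantifier patterns of the fragment. We also determine which fragments have the finite model property.

## 1 Introduction

Vardi [16] asked why modal logic is so robustly decidable. Most answers exhibit a larger decidable fragment of first-order logic, and the principal fragments form two families. One runs from two-variable logic $\mathrm{FO}^2$ [14] to its extension $\mathrm{FOC}^2$ with counting quantifiers [10, 15]. The other runs from the guarded fragment [2] to guarded and clique-guarded negation [3].

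Hella and Kuusisto [12] remark on how few such frameworks are known. They propose *one-dimensionality* and *uniformity* as a further explanation of decidability. On relations of arity at most two, their fragment $\mathrm{UF}_1$ is equality-free $\mathrm{FO}^2$. They support the proposal by proving two particular relaxations of $\mathrm{UF}_1$ undecidable. The borders of the other fragments have likewise been marked one extension at a time [9, 11]. Such results cannot tell us whether a decidable extension of a different kind has been overlooked.

We answer this question in the original setting of modal logic, that of unary and binary relations. We call a set of formulae a *modal fragment* if it satisfies four syntactic closure conditions (Definition 3.1). Every finite set of first-order formulae generates one. Our main theorem states that *a modal fragment is decidable if and only if it reduces to $\mathrm{FOC}^2$ or to clique-guarded negation logic*. A reduction may name finitely many elements, but must otherwise preserve the meaning of each formula. In particular, $\mathrm{FOC}^2$ is in this sense the greatest decidable modal fragment containing $\mathrm{FO}^2$.

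The closest earlier results concern other criteria or fixed families of logics. Van Benthem, ten Cate and Väänänen [5] prove Lindström theorems for graded modal logic and the binary guarded fragment, using model-theoretic properties rather than decidability. Ten Cate and Comer [7] find the *least* extensions of several fragments with Craig interpolation, and show that the extensions of $\mathrm{FO}^2$ with interpolation are undecidable. Jaakkola and Kuusisto [13] classify fragments generated by operators from fixed finite lists. Our classification allows arbitrary first-order formulae as generators.

We use several known devices. Constants are removed in the manner of Ajtai and Gurevich [1]. Passing to covers to remove accidental matches of a query is familiar from [4]. Completing a model with harmless two-element types comes from the model constructions for $\mathrm{FOC}^2$ [10]. The final tiling argument is of the standard kind, also used in [12].

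## 2 Preliminaries

A *vocabulary* is a finite set of unary and binary relation symbols. Constants and other auxiliary symbols are added only where stated. Formulae are built from atoms, including equalities, by $\top,\neg,\wedge,\exists$. Two elements of a model are *adjacent* if they are distinct and some binary relation holds between them in some direction. An element is *named* if it is the value of a constant.

The logic $\mathrm{GFO}^2$ is built from atoms by Boolean connectives and the *modal quantifications*
$$\exists x\,\varphi(x),\qquad \exists y\,\bigl(\gamma(x,y)\wedge\varphi(x,y)\bigr).$$
Here $\gamma$ is an atom containing $x$ and $y$, and $\varphi$ has no other free variables than those shown.

In $\mathrm{FOC}^2$ we allow constants, and Boolean combinations of formulae written in different pairs of variables. Satisfiability is decidable [10, 15], since free variables and constants can be simulated by singleton predicates.

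The logic $\mathrm{CGN}$ is the least set of formulae that contains the atoms, possibly with constants, and is closed under Boolean connectives and the following rule. If $\varphi_1,\dots,\varphi_n\in\mathrm{CGN}$, then the *basic formula*
$$\exists\bar y\,(\varphi_1\wedge\dots\wedge\varphi_n)$$
is in $\mathrm{CGN}$, provided that any two variables that are free in the same $\varphi_i$, at least one of them from $\bar y$, occur together in some $\varphi_j$ that is an atom. For sentences, this is a normal form for the clique-guarded negation logic of [3].

**Lemma 2.1.** *Every satisfiable formula of $\mathrm{CGN}$ has a finite model. Hence $\mathrm{CGN}$ is decidable.*

This follows from a theorem of Bárány, Gottlob and Otto [4]; see the appendix.

## 3 Modal fragments

Let $K_0$ and $K_1\neq\emptyset$ be disjoint finite sets of *tags*. A model $\mathfrak N$ with domain $K_0\cup(K_1\times M)$ has a *code* with domain $M$. For each symbol $R$ and each tuple $\bar k$ of tags of the right length, the code has a relation $R_{\bar k}$, with one argument for each entry of $\bar k$ in $K_1$. If there is no such entry, then $R_{\bar k}$ is unary and its non-emptiness codes the fact $R(\bar k)$.

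Given a formula and a tag for each of its free variables, its *translation* says of the code that the formula holds in $\mathfrak N$. We replace atoms by their codes, and each quantifier by a disjunction over the tags of its variable. Variables with tags in $K_0$ disappear, and an equality between variables with different tags becomes false. The symbols $R_{\bar k}$ can be chosen freely, so renaming is a special case.

A set $L$ of formulae *expresses* $\varphi$ if $\varphi$ is equivalent to a member of $L$.

**Definition 3.1.** A *modal fragment* is a recursively enumerable set $L$ of constant-free formulae such that the following conditions hold.

1. Subformulae of members of $L$ are in $L$.
2. The formulae expressed by $L$ include the atoms, and are closed under Boolean connectives, substitution of variables, and modal quantification.
3. If $\xi=\exists y\,\theta$ is in $L$ and $P$ is unary, then $L$ expresses $\xi^P:=\exists y\,(P(y)\wedge\theta)$.
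4. The formulae expressed by $L$ are closed under translations.

We call $L$ *decidable* if some algorithm decides satisfiability for all inputs from $L$.

A formula $\varphi$ *reduces* to a logic if the logic has a sentence $\alpha$ and a formula $\varphi'$, using finitely many new constants, such that every model can be expanded to a model of $\alpha$, and $\alpha\models\varphi\leftrightarrow\varphi'$. A fragment reduces to a logic if all its members do. The constants absorb phenomena of bounded size. For example, a formula that fails in all models with more than six elements reduces to both of our logics.

**Theorem 3.2.** *A modal fragment is decidable if and only if it reduces to $\mathrm{FOC}^2$ or to $\mathrm{CGN}$. Otherwise its satisfiability problem is $\Pi^0_1$-hard.*

Both logics are themselves modal fragments up to equivalence, and neither reduces to the other (Proposition 6.1).

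One direction of the theorem is immediate. Given $\varphi$, search for $\alpha$ and $\varphi'$ together with proofs of $\exists\bar c\,\alpha$ and $\alpha\to(\varphi\leftrightarrow\varphi')$. Then test $\alpha\wedge\varphi'$ for satisfiability. Propositions 4.6 and 5.3 give the other direction.

### 3.1 Intuitions underlying the proof

We ask whether the fragment can demand that a relation be *total*, and whether it can demand that a relation be *functional*. We then examine its quantifiers one at a time, from the inside out.

Suppose it can do neither. Then a witness for a quantifier cannot profit from being far from the other variables. It can profit from being different from them only in a way that finitely many constants account for. This leaves clique-guarded negation.

Suppose it can do at least one. If the existence of a witness depends on its relations to two other variables jointly, then the fragment can close triangles, and hence build a grid. If this never happens, only counting remains.

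### 3.2 Tests, forcing and grids

Fix a modal fragment $L$. It expresses every $\mathrm{GFO}^2$-sentence about a code. It also expresses *tests*. A test says, for all $u\in M$ or for all pairs $(u,v)$ in a given relation on $M$, that $\xi^P$ holds (or fails) in $\mathfrak N$ at a prescribed tuple. Each entry of the tuple is in $K_0$ or has the form $(k,u)$ or $(k,v)$.

We say that $L$ *forces* a sentence $\psi$ if it expresses a sentence $\Theta$ such that $\Theta\models\psi$, and every countably infinite model of $\psi$ expands to a model of $\Theta$. Forced sentences are closed under conjunction and translation. The fragment is *total* if it forces $\forall x\forall y\,U(x,y)$. It is *functional* if it forces "$E$ is a partial function".

**Lemma 3.3.** *Suppose $L$ expresses a sentence that implies*
$$\forall u\forall v\forall w\,\bigl(r(u,v)\wedge s(u,w)\to t(v,w)\bigr),\tag{$\triangle$}$$
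*and that holds in some expansion of $(M,r,s,t)$ whenever $r,s,t$ are permutations of a countably infinite set $M$ with $s=t\circ r$. Then satisfiability for $L$ is $\Pi^0_1$-hard.*

*Proof.* Take two renamed copies of the sentence, with $(r,s,t)$ equal to $(H,V,K)$ and to $(K,V,H)$. Given a finite set of tiles, add a $\mathrm{GFO}^2$-sentence saying that every element has an $H$-successor, a $V$-successor and exactly one tile, and that tiles match along $H$ and $V$.

The two instances of $(\triangle)$ give $H(u,v)\wedge V(u,w)\wedge V(v,z)\to H(w,z)$. So every model receives a homomorphism from the grid $\mathbb N^2$, and yields a tiling. Conversely, if the tiles tile $\mathbb N^2$, they tile $\mathbb Z^2$. We obtain a model by letting $H,V,K$ be the shifts by $(1,0)$, $(0,1)$, $(-1,1)$.

An equivalent member of $L$ can be found by proof search, and the tiling problem is $\Pi^0_1$-hard [6]. ∎

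## 4 Fragments that are neither total nor functional

In this section, models interpret a vocabulary $\sigma$ and a finite tuple $\bar c$ of constants. Homomorphisms preserve the constants.

### 4.1 Covers and doublings

Let $g:\mathfrak N\to\mathfrak B$ be a homomorphism. Consider a non-empty family of homomorphisms $s:\mathfrak B\to\mathfrak N$ with $g\circ s=\mathrm{id}$, and call their images *sheets*. We say that $\mathfrak N$ *covers* $\mathfrak B$ if every element and every adjacent pair lies in a sheet, and a finite set lies in a sheet whenever all its pairs do.

**Lemma 4.1.** *If $\mathfrak N$ covers $\mathfrak B$, then a tuple that lies in a sheet satisfies the same $\mathrm{CGN}$-formulae as its image.*

*Proof.* Use induction. Atoms and Boolean connectives are clear. For a basic formula, witnesses in $\mathfrak B$ can be carried into the sheet of the tuple. Given witnesses in $\mathfrak N$, any two arguments of a conjunct are equal, adjacent, or both in the tuple. So the arguments of each conjunct lie in a sheet, and the images of the witnesses are witnesses. ∎

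Let $S\subseteq C$ contain the constants of $\mathfrak C$. The *doubling* $\mathfrak C+_S\mathfrak C$ is the union of two copies of $\mathfrak C$, its *sides*, glued along $S$. We write $a^0,a^1$ for the copies of $a$. The doubling covers $\mathfrak C$, with the sides as sheets.

More generally, partition $C$ as $S\cup T_1\cup T_2$, and let $E\subseteq M^2$ have domain and range $M$. For $(u,v)\in E$, let $\mathfrak C_{uv}$ be the copy of $\mathfrak C$ on $S\cup(T_1\times\{u\})\cup(T_2\times\{v\})$. The union $\mathfrak C[E]$ of these copies covers $\mathfrak C$, with the copies as sheets. If $\mathfrak C$ is finite, take $K_0=S$ and $K_1=T_1\cup T_2$. A $\mathrm{GFO}^2$-sentence then says that $E$ has full domain and range and that the coded model is $\mathfrak C[E]$.

**Lemma 4.2.** *The statement that a given $\mathrm{CGN}$-formula holds in $\mathfrak C+_S\mathfrak C$ at $(a_1^{i_1},\dots,a_n^{i_n})$ is expressed by a $\mathrm{CGN}$-formula about $(\mathfrak C,S)$ and $\bar a$.*

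*Proof.* Replace quantifiers by disjunctions over sides. To each atom whose variables $x,y$ are on different sides, add the conjunct $S(x)\vee S(y)$. ∎

Fix a tuple $\bar a$ in a model $\mathfrak X$. A *gap* is a pair of distinct non-adjacent elements, neither named by $\bar c$, and not both in $\bar a$. A tuple is *tight* if it contains no gap.

Suppose $X\subseteq C$ and the inclusion is a homomorphism $\mathfrak X\to\mathfrak C$. We then call $\mathfrak X$ a *weak submodel*. To *separate* a gap $\{u,v\}$ of $\mathfrak X$, where $v\notin\bar a$, replace $\mathfrak C$ by its doubling over $X\setminus\{u,v\}$. Identify $v$ with $v^1$ and every other $x\in X$ with $x^0$. Then $\mathfrak X$ is again a weak submodel.

The *size* of a formula is its number of atoms, connectives and quantifiers.

**Lemma 4.3.** *Let $\mathfrak X$ be a weak submodel of a finite model $\mathfrak C$. Suppose the two agree, at all tight tuples of $\mathfrak X$, on all $\mathrm{CGN}$-formulae of size at most $\ell$. After finitely many separations, they agree on these formulae at all tuples of $\mathfrak X$.*

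*Proof.* We may assume there are $m\geq1$ gaps. Separate them in cyclic order, obtaining $\mathfrak C_0=\mathfrak C,\mathfrak C_1,\dots$. At each step a tight tuple lies on one side, so agreement at tight tuples persists by Lemma 4.1.

Up to renaming, there are finitely many formulae of size at most $\ell$. We show by induction on size that $\mathfrak X$ and $\mathfrak C_t$ agree on each of them for all large $t$. For atoms, note that the elements of a separated gap remain non-adjacent. Boolean connectives are immediate.

Let $\varphi(\bar z)=\exists\bar y\,(\varphi_1\wedge\dots\wedge\varphi_n)$ be basic. We may assume that every conjunct contains a variable of $\bar y$, that all these variables occur, and that they are connected through the atomic conjuncts. Otherwise $\varphi$ is equivalent to a Boolean combination of smaller formulae. Each variable of $\bar z$ then shares an atom with one of $\bar y$. Witnesses in $\mathfrak X$ are witnesses in $\mathfrak C_t$ for large $t$, by the induction hypothesis.

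Conversely, let $t$ be large and let $\varphi$ hold in $\mathfrak C_t$ at a tuple $\bar z$ from $X$. We may assume that $\bar z$ contains a gap. If some witness lies in $X$, make its variable free and apply the induction hypothesis to this smaller formula.

Otherwise the witnesses avoid the set along which $\mathfrak C_t$ was glued. Being connected, they all lie on one side, and so does $\bar z$. Thus the gap separated at this step is not contained in $\bar z$. By Lemma 4.1, the witnesses fold to witnesses for $\bar z$ in $\mathfrak C_{t-1}$, and we repeat the argument there. Since one of the last $m$ steps separates a gap in $\bar z$, some witness falls into $X$ within $m$ repetitions. ∎

### 4.2 The analysis of one quantifier

Fix $\xi(\bar x)=\exists y\,\theta(\bar x,y)$ in $L$. Assume that $\alpha$ is a sentence and $\theta'$ a formula of $\mathrm{CGN}$, with constants $\bar c$, such that $\alpha\models\theta\leftrightarrow\theta'$. Covers of models of $\alpha$ satisfy $\alpha$, so Lemma 4.1 applies to $\theta$ in them.

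**Lemma 4.4.** *Suppose $L$ is not total. Let $\mathfrak C\models\alpha$ be finite, let $S$ contain the constants, and let $b\notin S\cup\bar a$. If $\mathfrak C\models\neg\theta(\bar a,b)$, then $\mathfrak C+_S\mathfrak C\models\neg\theta(\bar a^0,b^1)$.*

*Proof.* Call a counterexample $(\mathfrak C,S,\bar a,b)$, finite or not, *bad*. Its *distance* is the length of a shortest path from $\bar a\setminus S$ to $b$ that avoids $S$, or $\infty$ if there is none.

The distances of finite bad quadruples are bounded. Indeed, $\theta$ fails at $(\bar a^0,b^0)$ in the doubling. Delete $S$ from the doubling, recording the relations to its elements by unary predicates. Then $\theta$ becomes a formula of no greater quantifier rank about what remains. If the distance is large, $(\bar a^0,b^0)$ and $(\bar a^0,b^1)$ have isomorphic neighbourhoods of large radius there. By Gaifman's locality theorem [8], a radius depending only on the rank makes them agree on the formula.

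Suppose there is a finite bad quadruple, and choose one of maximum distance $d$. By Lemmas 4.2 and 2.1, no infinite bad quadruple has greater distance either: being bad with distance greater than $d$ is a $\mathrm{CGN}$-statement.

Put $T_2=\{b\}$ and $T_1=C\setminus(S\cup\{b\})$. Let $\bar a_u$ be the copy of $\bar a$ with index $u$, and let $b_v=(b,v)$. Let $\Theta$ say that the coded model is $\mathfrak N=\mathfrak C[E]$ with $P=\{b\}\times M$, and that $\xi^P(\bar a_u)$ fails for every $u$.

If $E=M^2$, each $(\bar a_u,b_v)$ lies in a sheet, so $\Theta$ holds. Conversely, assume $\Theta$ and suppose $(u,v)\notin E$. A path from $\bar a_u\setminus S$ to $b_v$ avoiding $S$ first meets $P$ at some $b_{v'}$ with $v'\neq v$, after at least $d$ steps. So its length exceeds $d$.

Moreover, $\mathfrak N+_S\mathfrak N$ covers $\mathfrak C+_S\mathfrak C$, the sheets being unions of one sheet from each side. Hence $\theta$ holds there at $(\bar a_u^0,b_v^1)$. But $\theta(\bar a_u,b_v)$ fails in $\mathfrak N$, so $(\mathfrak N,S,\bar a_u,b_v)$ is bad with distance greater than $d$. This is impossible. So $\Theta$ forces $E=M^2$, and $L$ is total. ∎

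A map $h:\mathfrak A\to\mathfrak B$ is *$\bar a$-tight* if it preserves all $\mathrm{CGN}$-formulae at all tight tuples. Such a map is a homomorphism, and is injective on each tight tuple.

If $\bar a$ in $\mathfrak A$ and $\bar b$ in $\mathfrak B$ satisfy the same $\mathrm{CGN}$-formulae, there is an $\bar a$-tight map into an elementary extension of $\mathfrak B$ that sends $\bar a$ to $\bar b$. This follows by compactness. Any finitely many requirements, together with atoms witnessing the adjacencies involved, form a basic formula true of $\bar a$.

**Lemma 4.5.** *Suppose $L$ is not total. Let $h:\mathfrak A\to\mathfrak B$ be an $\bar a$-tight map between models of $\alpha$, and suppose $h(p)$ is neither in $h(\bar a)$ nor named by $\bar c$. If $\mathfrak A\models\theta(\bar a,p)$, then $\mathfrak B\models\theta(h(\bar a),h(p))$.*

*Proof.* Suppose not. Let $C$ be the disjoint union of $A$ and $B$, with the constants identified. Let $g:C\to B$ extend $h$ and the identity. Put a tuple into $R^{\mathfrak C}$ if $g$ is injective on its elements and maps it into $R^{\mathfrak B}$. Then $\mathfrak C$ covers $\mathfrak B$, with all sections of $g$ giving sheets, and $\mathfrak A$ is a weak submodel of $\mathfrak C$.

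The tight tuples of $\mathfrak A$ lie in sheets, and so does $(\bar a,p)$. With $\ell$ the size of $\theta'$, we therefore have:

- $\mathfrak A$ is a weak submodel of $\mathfrak C$, and $p\notin\bar a\cup\bar c$;
- $\mathfrak A\models\theta'(\bar a,p)$ and $\mathfrak C\models\alpha\wedge\neg\theta'(\bar a,p)$;
- the two models agree at tight tuples on formulae of size at most $\ell$.

Represent $\mathfrak A$ inside $\mathfrak C$ by new relation symbols, and $\bar a,p$ by new constants. These statements then form a $\mathrm{CGN}$-sentence. For the last one, observe that the non-constant entries of a tight tuple are pairwise equal or adjacent. So the existence of a disagreement is a finite disjunction of basic formulae.

By Lemma 2.1, we may thus assume that $\mathfrak A$ and $\mathfrak C$ are finite and satisfy the three statements. Apply Lemma 4.3. At every separation, $\bar a$ stays on side $0$ and $\theta(\bar a,p)$ stays false. This follows from Lemma 4.4 if $p$ moves to side $1$, and from Lemma 4.1 otherwise. Yet eventually $\theta'(\bar a,p)$ becomes true, a contradiction. ∎

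### 4.3 Reduction to CGN

**Proposition 4.6.** *A modal fragment that is neither total nor functional reduces to $\mathrm{CGN}$.*

*Proof.* Fix $\sigma$. In $\omega$ stages, introduce for each $\mathrm{CGN}$-formula $\psi(x)$ a new constant $c_\psi$ with the axiom $\exists x\,\psi\to\psi(c_\psi)$. Call the resulting theory $\mathcal H$. Every $\sigma$-model expands to a model of $\mathcal H$. In such a model, a $\mathrm{CGN}$-formula true of an unnamed element is true of infinitely many named ones.

We show by induction that every $\sigma$-formula of $L$ is equivalent modulo $\mathcal H$ to a $\mathrm{CGN}$-formula. By compactness, this suffices. The only non-trivial case is $\xi=\exists y\,\theta$, where the induction hypothesis supplies $\alpha,\theta',\bar c$ as in Section 4.2.

Suppose the claim fails for $\xi$. By compactness, there are models $\mathfrak A,\mathfrak B$ of $\mathcal H$ and tuples $\bar a,\bar b$ satisfying the same $\mathrm{CGN}$-formulae, with
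$$\mathfrak A\models\theta(\bar a,p),\qquad\mathfrak B\models\neg\xi(\bar b).$$
The element $p$ is unnamed and outside $\bar a$, since otherwise $\theta'(\bar a,p)$ would transfer to $\mathfrak B$.

From now on, tightness and doublings refer only to the constants $\bar c$. After extending $\mathfrak B$ elementarily, take an $\bar a$-tight map $h$ with $h(\bar a)=\bar b$. Put $b=h(p)$, which is not named by $\bar c$. By Lemma 4.5, $b$ is an entry of $\bar b$. We claim that

- (a) $\mathfrak B\models\neg\theta(\bar b,b)$;
- (b) $\mathfrak B+_{B\setminus\{b\}}\mathfrak B\models\theta(\bar b^0,b^1)$;
- (c) $\mathfrak B+_{\bar c}\mathfrak B\models\neg\theta(\bar b^0,b^1)$.

Claim (a) is clear. For (b), send $p$ to $b^1$ and every other $a\in A$ to $h(a)^0$. As $h$ is injective on tight tuples, each of them is sent into one side. So this map is $\bar a$-tight, and Lemma 4.5 applies.

For (c), every $\mathrm{CGN}$-formula true of $p$ is true of infinitely many named elements of $\mathfrak A$, and hence of $\mathfrak B$. So an elementary extension of $\mathfrak B$ contains some $b'\notin\bar b$ satisfying the same $\mathrm{CGN}$-formulae over $\bar c$ as $b$. Take a $b$-tight map $f$ from $\mathfrak B$ into a further extension, with $f(b)=b'$. The identity on side $0$ and $f$ on side $1$ form a $\bar b^0$-tight map on $\mathfrak B+_{\bar c}\mathfrak B$. If (c) failed, Lemma 4.5 would give $\theta(\bar b,b')$, contrary to $\neg\xi(\bar b)$.

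By Lemmas 4.2 and 2.1, there is a finite model $\mathfrak C\models\alpha$ satisfying (a)–(c), again with $b\in\bar b$ not named by $\bar c$. Let $S$ be its set of constants, $T_2=\{b\}$, and $T_1$ the rest. Let $\bar b_{uv}$ be the copy of $\bar b$ in $\mathfrak C_{uv}$. Let $\Theta$ say that the coded model is $\mathfrak C[E]$ with $P=\{b\}\times M$, and that $\xi^P(\bar b_{uv})$ fails whenever $E(u,v)$.

Then $\Theta$ implies that $E$ is a function. Suppose $E(u,v)$ and $E(u,v')$ with $v\neq v'$. Map the two sides of $\mathfrak C+_{C\setminus\{b\}}\mathfrak C$ onto $\mathfrak C_{uv}$ and $\mathfrak C_{uv'}$. This map is $\bar b^0$-tight, so (b) and Lemma 4.5 give $\theta(\bar b_{uv},(b,v'))$, a contradiction.

Conversely, let $E$ be a surjective function on an infinite set $M$, and let $E(u,v)$. By (a), the element $(b,v)$ is not a witness for $\bar b_{uv}$. Send the copies $\mathfrak C_{u'v}$ to side $0$ of $\mathfrak C+_{\bar c}\mathfrak C$, and all other copies to side $1$. This is a cover whose sheets are unions of one copy of each kind. By (c), no other element of $P$ is a witness. So $\Theta$ holds.

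Finally, every partial function on a countably infinite set $M$ extends, when placed on $\{0\}\times M$, to a surjective function on $\{0,1\}\times M$. A translation of $\Theta$ therefore lets $L$ force an arbitrary partial function. So $L$ is functional, a contradiction. ∎

## 5 Total and functional fragments

Throughout this section, $L$ is total or functional, and $\sigma$ is a fixed vocabulary.

### 5.1 Tables

A *table* $\beta(x,y)$ is a conjunction that decides $R(x,y)$ and $R(y,x)$ for every binary $R\in\sigma$. Its converse is $\beta^{-1}$. The *null table* $o$ makes all these atoms false. A table is *permitted* if it is non-null or $L$ is total. A *$(\beta,\psi)$-neighbour* of $x$ is an element $y\neq x$ with $\beta(x,y)\wedge\psi(y)$.

We define a new theory $\mathcal H$ in $\omega$ stages. For every quantifier-free formula $\psi(x)$ over the symbols introduced so far, add a constant $c_\psi$. Add also a unary predicate $Q=Q_{\beta,\psi,n}$ for each permitted $\beta$ and each $n\geq1$. The axioms are the following.

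- (H1) If some element satisfies $\psi$, then $c_\psi$ does.
- (H2) Every element of $Q$ has at least $n$ $(\beta,\psi)$-neighbours.
- (H3) The converse of (H2), *included only if $n=1$ or $L$ is functional*.
- (H4) For all constants $c,c_1,\dots,c_n$: if $c_1,\dots,c_n$ are distinct $(\beta,\psi)$-neighbours of $c$, then $Q(c)$.

Every $\sigma$-model expands to a model of $\mathcal H$ by giving each $Q$ its intended meaning. By (H1), a quantifier-free formula true of an unnamed element is true of infinitely many named ones.

Let $\sigma^*\supseteq\sigma$ be a finite set of these symbols that contains the symbols of $\psi$ whenever it contains $Q_{\beta,\psi,n}$. Let $\alpha$ be the conjunction of the finitely many axioms over $\sigma^*$. The *colour* of an element is its quantifier-free type over $\sigma^*$.

The fragment $L$ forces $\alpha$ in coded models whose constants are given elements of $K_0$. To see this, represent each constant by a singleton predicate, whose code is fixed by a $\mathrm{GFO}^2$-sentence. Then (H1) and (H4) are $\mathrm{GFO}^2$-sentences. For (H2), use $n$ disjoint auxiliary relations, each leading from every element of $Q$ to a suitable neighbour. For (H3), cover the pairs leading from elements outside $Q$ to their $(\beta,\psi)$-neighbours by $n-1$ partial functions. These pairs are guarded by an atom of $\beta$, or by a forced total relation.

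A table $\beta$ is *free* for colours $(\pi,\pi')$ if two conditions hold. First, $\pi$ contains every $Q_{\beta,\psi,n}\in\sigma^*$ that is subject to (H3) and for which $\pi'$ implies $\psi$. Second, the same holds for $\beta^{-1}$ and $(\pi',\pi)$. Thus adding such a pair to a model cannot violate (H3).

If $L$ is not total, $o$ is always free. If $L$ is not functional, every table realised by distinct elements in a model of $\mathcal H$ is free for their colours.

**Lemma 5.1.** *In a model of $\mathcal H$, let $u$ be unnamed and let $\pi'$ be the colour of an unnamed element. Then $u$ has a free table to all but finitely many of the infinitely many named elements of colour $\pi'$.*

*Proof.* Let $\pi$ be the colour of $u$. Discard the finitely many named elements whose table from $u$ occurs only finitely often between $u$ and colour $\pi'$. Let $w$ be a remaining one, with table $\beta$. Then $u$ has infinitely many $(\beta,\pi')$-neighbours. As $u$ is unnamed and satisfies $\pi(x)\wedge\beta(x,w)$, the element $w$ has infinitely many $(\beta^{-1},\pi)$-neighbours. Apply (H3). ∎

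Let $\mathfrak E\models\mathcal H$ be countable. An *amalgam* of $\mathfrak E$ is a $\sigma^*$-model consisting of the named elements of $\mathfrak E$ and of copies $u^n$, for $n\in\mathbb Z\setminus\{0\}$, of each unnamed element $u$. Each $u^n$ has the same colour as $u$, and the same tables to named elements. For each pair of distinct unnamed elements $u,v$, their table is given either to all pairs $(u^n,v^n)$ or to all pairs $(u^n,v^{-n})$. We use the first option unless stated otherwise. All *remaining pairs* receive arbitrary free tables, which exist by Lemma 5.1.

**Lemma 5.2.** *Every amalgam satisfies $\alpha$.*

*Proof.* Axioms (H1) and (H4) are clear. Every element retains a copy of each of its neighbours, which gives (H2). For (H3), consider an element outside $Q_{\beta,\psi,n}$. If it is a copy of an unnamed element, freeness ensures that the remaining pairs give it no new $(\beta,\psi)$-neighbour. If it is named, all its $(\beta,\psi)$-neighbours in $\mathfrak E$ are named, since otherwise there would be infinitely many. So it gains none. ∎

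### 5.2 Reduction to FOC²

**Proposition 5.3.** *Let $L$ be total or functional. Either satisfiability for $L$ is $\Pi^0_1$-hard, or every $\sigma$-formula of $L$ is equivalent modulo $\mathcal H$ to a quantifier-free formula, for every $\sigma$. In the second case, $L$ reduces to $\mathrm{FOC}^2$.*

*Proof.* For the last assertion, take finitely many axioms that prove the equivalence, and replace each $Q$ by its intended definition in $\mathrm{FOC}^2$. Axioms (H2)–(H4) become valid, and (H1) can always be satisfied by choosing the constants.

Assume that $L$ is not $\Pi^0_1$-hard. We argue by induction. Let $\xi=\exists y\,\theta$ be in $L$, with $\theta$ equivalent modulo $\mathcal H$ to a quantifier-free $\theta'$. Suppose $\xi$ has no such equivalent. Then there are countable models $\mathfrak A,\mathfrak B$ of $\mathcal H$ and tuples $\bar a,\bar b$ of the same quantifier-free type, with
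$$\mathfrak A\models\theta(\bar a,p),\qquad\mathfrak B\models\neg\xi(\bar b).$$
As before, $p$ is unnamed and outside $\bar a$.

Replace the named entries of $\bar a,\bar b$ by their names, and identify repeated entries. Thus $a_1,\dots,a_k$ are distinct and unnamed. Choose $\sigma^*$ to contain these names and the symbols of $\theta'$, and so that $\alpha\models\theta\leftrightarrow\theta'$. Let $\pi_0,\pi_1,\dots,\pi_k$ be the colours of $p,a_1,\dots,a_k$.

Consider distinct elements $y,x_1,\dots,x_k$ with these colours in a model of $\alpha$, where $\bar x$ has the same tables among its entries as $\bar a$. The truth of $\theta(\bar x,y)$ depends only on the tables $\beta_j$ of the pairs $(x_j,y)$. Write $g(\bar\beta)\in\{0,1\}$ for this truth value. A table in position $j$ is called free if it is free for $(\pi_j,\pi_0)$.

Let $\bar\tau$ be the tables of the pairs $(a_j,p)$, so $g(\bar\tau)=1$. Applying Lemma 5.1 in $\mathfrak B$ gives free tables $\bar\delta$ with $g(\bar\delta)=0$. We write $\bar\delta[J]$ for the result of replacing $\delta_j$ by $\tau_j$ for all $j\in J$.

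We use coded models in which $K_0$ is the set of values of the constants of $\sigma^*$, and $K_1=\{0,\dots,k,*\}$. Let $\Gamma$ force that $\alpha$ holds and that each $(j,u)$ with $j\leq k$ has colour $\pi_j$. Until Step 5, let $P=\{0\}\times M$.

**Step 1: we may assume $\bar\delta=\bar o$ if $L$ is not total.** Suppose $L$ is not total and $g(\bar o)=1$. Add the following conditions to $\Gamma$, for all $u$ and $w$:

- the tuple $((1,u),\dots,(k,u))$ has the tables of $\bar a$, and $\xi^P$ fails at it;
- the table of $((j,u),(0,w))$ is $\delta_j$ if $U(u,w)$, and $o$ otherwise.

These conditions are expressed by $L$, and they imply $U=M^2$.

For $U=M^2$ they can be satisfied. Take $M=\mathbb Z_+$ and an amalgam of $\mathfrak A$ in which $(j,u)$ is $a_j^u$ and $(0,w)$ is $p^{-w}$. Give all the relevant remaining pairs the tables $\delta_j$. Here and below, the unused elements outside $K_0$ form the sort $\{*\}\times M$. So $L$ is total, a contradiction. Hence $g(\bar o)=0$, and we replace $\bar\delta$ by $\bar o$.

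**Step 2: two forbidden configurations.** Call $\bar\beta$ *admissible* if there are $\mathfrak E,\bar e,e_0$ as follows. The pair $(\mathfrak E,\bar e)$ is a countable elementary extension of $(\mathfrak A,\bar a)$ or of $(\mathfrak B,\bar b)$. The element $e_0\notin\bar e$ is unnamed and of colour $\pi_0$. Each $\beta_j$ is either free or the table of $(e_j,e_0)$.

Let $\bar\beta$ be admissible. Let $\bar\varepsilon$ be free with $g(\bar\varepsilon)=0$, where $\bar\varepsilon=\bar o$ if $L$ is not total. Fix a position $i$. Let $\bar x_{uv}$ be the tuple with entry $(i,u)$ in position $i$ and entry $(j,v)$ in each position $j\neq i$. Add the following conditions to $\Gamma$:

- if $r(u,v)$, then $\bar x_{uv}$ has the tables of $\bar a$;
- the table of $((i,u),(0,w))$ is $\beta_i$ if $s(u,w)$, and $\varepsilon_i$ otherwise;
- for $j\neq i$, the table of $((j,v),(0,w))$ is $\beta_j$ if $t(v,w)$, and $\varepsilon_j$ otherwise.

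These are guarded, using a forced total relation when $\bar\varepsilon\neq\bar o$. For $r(u,v)$, the truth of $\theta(\bar x_{uv},(0,w))$ is now a function $G$ of the truth values of $s(u,w)$ and $t(v,w)$. We have $G(0,0)=0$ and $G(1,1)=g(\bar\beta)$.

The conditions can be satisfied for any permutations $r,s,t$ of $M=\mathbb Z_+$ with $s=t\circ r$. In an amalgam of $\mathfrak E$, let
$$(0,w)=e_0^{\,w},\qquad(i,u)=e_i^{\,s(u)},\qquad(j,v)=e_j^{\,t(v)}\quad(j\neq0,i).$$
If $\beta_j$ differs from the table of $(e_j,e_0)$, give the latter table to the pairs $(e_j^n,e_0^{-n})$. All prescriptions not already met then concern remaining pairs and ask for free tables. In this model, $\xi^P(\bar x_{uv})$ has truth value $g(\bar\beta)$ whenever $r(u,v)$.

By Lemma 3.3, neither of the following can occur.

- **(I)** $G(1,0)=1$ and $G(1,1)=0$. Otherwise, demand that $\xi^P(\bar x_{uv})$ fail whenever $r(u,v)$. This implies $(\triangle)$.
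- **(II)** $L$ is functional and $G$ is conjunction. Otherwise, demand that $\xi^P(\bar x_{uv})$ hold whenever $r(u,v)$, and force $s$ to be a partial function. This also implies $(\triangle)$.

**Step 3: a single position makes $g$ true.** Choose $J$ of least size with $g(\bar\delta[J])=1$, and choose $i\in J$. Suppose $|J|\geq2$.

If $L$ is functional, take $\bar\varepsilon=\bar\delta$ and $\bar\beta=\bar\delta[J]$. By minimality, $G$ is conjunction, contradicting (II).

If $L$ is not functional, it is total and all $\tau_j$ are free. Take $\bar\varepsilon=\bar\delta[J\setminus\{i\}]$ and $\bar\beta=\bar\delta[\{i\}]$. Then $G(1,0)=g(\bar\delta[J])=1$ and $G(1,1)=0$, contradicting (I).

Thus $J=\{i\}$. In particular $\tau_i\neq\delta_i$, so $\tau_i$ is permitted. Applying (I) with $\bar\varepsilon=\bar\delta$ gives:
$$\text{every admissible }\bar\beta\text{ with }\beta_i=\tau_i\text{ has }g(\bar\beta)=1.\tag{$*$}$$

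**Step 4: counting neighbours.** Since $\neg\xi(\bar b)$ holds, $(*)$ shows that $b_i$ has no unnamed $(\tau_i,\pi_0)$-neighbour outside $\bar b$, in any countable elementary extension of $\mathfrak B$. By compactness, there is a finite set $D$ of constants such that, with $\psi(y):=\pi_0(y)\wedge y\notin D$, all $(\tau_i,\psi)$-neighbours of $b_i$ are in $\bar b$. Let $n$ be their number.

The element $a_i$ has $n$ such neighbours in $\bar a$, and also has $p$. If $Q_{\tau_i,\psi,n+1}$ were subject to (H3), it would hold of $a_i$, and hence of $b_i$, contradicting (H2). So $L$ is not functional, and $n\geq1$.

Consequently $L$ is total, and all realised tables are free. There is also some $j\neq i$ such that $\pi_j=\pi_0$ and $(b_i,b_j)$ has table $\tau_i$.

**Step 5: $L$ is functional after all.** Choose a named element $w_0$ of $\mathfrak B$ that has colour $\pi_0$ and agrees with $b_j$ on all predicates $Q_{\beta,\pi_0,k+1}$. Let $\bar\mu$ be the tables of the pairs $(b_l,w_0)$.

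Since $b_j$ is unnamed, $w_0$ has infinitely many named $(\mu_j^{-1},\pi_0)$-neighbours. By (H4) for $w_0$ and (H2) for $b_j$, the element $b_j$ has such a neighbour $w_1\notin\bar b$. Let $\bar\nu$ be the tables of the pairs $(b_l,w_1)$. Both $\bar\mu$ and $\bar\nu$ are free, and
$$g(\bar\mu)=g(\bar\nu)=0,\qquad\nu_j=\mu_j^{-1}.$$
By $(*)$, replacing $\mu_i$ by $\tau_i$ makes $g$ true.

Now let $P=\{j\}\times M$, and add the following conditions to $\Gamma$:

- if $r(u,v)$, then $\bar x_{uv}$ has the tables of $\bar a$, and $\xi^P$ fails at it;
- any two distinct elements of $M$ can be ordered as $v,w$ so that $((l,v),(j,w))$ has table $\mu_l$ for all $l\in\{1,\dots,k\}\setminus\{i\}$.

Since $L$ is total, these conditions can be forced. They imply that $r$ is a partial function. Suppose $r(u,v)$ and $r(u,w)$ with $v\neq w$, ordered as in the second condition. The pair $((i,u),(j,w))$ has table $\tau_i$, because it occurs in $\bar x_{uw}$. So $(j,w)$ is a witness for $\xi^P(\bar x_{uv})$, a contradiction.

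Conversely, let $r$ be any partial function on $M=\mathbb Z_+$. In an amalgam of $\mathfrak B$, put $(i,u)=b_i^{-u}$, $(0,u)=b_j^{-u}$, and $(l,v)=b_l^{\,v}$ for the other positions $l$. Assign free tables to remaining pairs as follows.

- For $l\neq i$ and $v\neq w$, give $((l,v),(j,w))$ the table $\mu_l$ if $v<w$, and $\nu_l$ if $v>w$. For $l=j$ this is consistent, since $\nu_j=\mu_j^{-1}$.
- If $r(u)=v$, give $((i,u),(l,v))$ the table of $(b_i,b_l)$ for each $l\neq i$. For $w\neq v$, give $((i,u),(j,w))$ the table $\mu_i$ if $v<w$, and $\nu_i$ if $v>w$.

Let $r(u)=v$. The element $(j,v)$ is not a witness for $\bar x_{uv}$, because $\theta'(\bar b,b_j)$ is false. Every other element of $P$ has tables $\bar\mu$ or $\bar\nu$ from $\bar x_{uv}$, and is not a witness either. So all conditions hold.

Thus $L$ is functional, contradicting Step 4. ∎

This completes the proof of Theorem 3.2.

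## 6 Expressivity

**Proposition 6.1.** *The constant-free parts of $\mathrm{FOC}^2$ and $\mathrm{CGN}$ are modal fragments, up to equivalence. Neither reduces to the other.*

See the appendix for the proof. Very little expressive power commits a decidable fragment to one of the two families.

**Corollary 6.2.** *Let $L$ be a decidable modal fragment.*

1. *If $L$ expresses $\exists x\exists y\,\neg R(x,y)$ or $\exists^{\geq2}y\,R(x,y)$, then $L$ reduces to $\mathrm{FOC}^2$.*
2. *If $L$ expresses composition, $\exists y\,(R(x,y)\wedge S(y,z))$, then $L$ reduces to $\mathrm{CGN}$.*

*Proof.* In the first case $L$ is total or functional, and Proposition 5.3 applies.

In the second case, $L$ can use converses of relations through auxiliary symbols. If it were total, it would force $(\triangle)$ directly. If it were functional, it would force $s$ to be a partial function together with
$$\forall u\forall v\,\bigl(r(u,v)\to\exists w\,(s(u,w)\wedge t(v,w))\bigr).\tag{$\dagger$}$$
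Either would contradict Lemma 3.3. So Proposition 4.6 applies. ∎

The sentence $\exists x\exists y\,\neg R(x,y)$ is the one that separates $\mathrm{UF}_1$ from guarded negation in [12]. By the corollary, any decidable modal fragment that expresses it already reduces to $\mathrm{FOC}^2$.

**Corollary 6.3.** *A modal fragment has the finite model property if and only if it is decidable and not functional.*

*Proof.* The finite model property implies decidability. A functional fragment forces the existence of a surjective partial function that is not total, which requires an infinite model.

Conversely, let $L$ be decidable and not functional. If it is not total, apply Proposition 4.6 and Lemma 2.1. If it is total, each of its formulae is equivalent to a quantifier-free one modulo finitely many axioms (H1)–(H4), with (H3) used only for $n=1$. With auxiliary relations for (H2) and singleton predicates for constants and free variables, all this can be written in $\mathrm{FO}^2$. That logic has the finite model property [14]. ∎

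## 7 Conclusion

On unary and binary relations, the two known frameworks account for every decidable modal fragment. A fragment may count and relate arbitrary pairs of elements, or it may speak about cycles. Beyond what finitely many constants can do, it cannot have both abilities and remain decidable.

The theorem has definite limits. It concerns satisfiability over all models, and we have not proved its analogue for finite satisfiability. It uses equality and all four closure conditions, so it does not cover the classical prefix classes. It also leaves higher arities open. There $\mathrm{UF}_1$ quantifies in blocks and is not closed under subformulae in our sense. A classification for fragments built from quantifier blocks would show whether uniformity is similarly unavoidable in that setting.

## References

[1] M. Ajtai and Y. Gurevich. Datalog vs first-order logic. *J. Comput. Syst. Sci.* 49, 1994.

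[2] H. Andréka, J. van Benthem and I. Németi. Modal languages and bounded fragments of predicate logic. *J. Philos. Logic* 27, 1998.

[3] V. Bárány, B. ten Cate and L. Segoufin. Guarded negation. *J. ACM* 62(3), 2015.

[4] V. Bárány, G. Gottlob and M. Otto. Querying the guarded fragment. *Log. Methods Comput. Sci.* 10(2:3), 2014.

[5] J. van Benthem, B. ten Cate and J. Väänänen. Lindström theorems for fragments of first-order logic. *Log. Methods Comput. Sci.* 5(3:3), 2009.

[6] R. Berger. The undecidability of the domino problem. *Mem. Amer. Math. Soc.* 66, 1966.

[7] B. ten Cate and J. Comer. Craig interpolation for decidable first-order fragments. *Log. Methods Comput. Sci.* 21(3:22), 2025.

[8] H. Gaifman. On local and non-local properties. In *Proceedings of the Herbrand Symposium*, 1982.

[9] E. Grädel. On the restraining power of guards. *J. Symb. Logic* 64, 1999.

[10] E. Grädel, M. Otto and E. Rosen. Two-variable logic with counting is decidable. In *LICS*, 1997.

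[11] E. Grädel, M. Otto and E. Rosen. Undecidability results on two-variable logics. *Arch. Math. Logic* 38, 1999.

[12] L. Hella and A. Kuusisto. One-dimensional fragment of first-order logic. arXiv:1404.4004, 2014.

[13] R. Jaakkola and A. Kuusisto. Algebraic classifications for fragments of first-order logic and beyond. arXiv:2005.01184, 2020.

[14] M. Mortimer. On languages with two variables. *Z. Math. Logik Grundlagen Math.* 21, 1975.

[15] L. Pacholski, W. Szwast and L. Tendera. Complexity of two-variable logic with counting. In *LICS*, 1997.

[16] M. Y. Vardi. Why is modal logic so robustly decidable? In *Descriptive Complexity and Finite Models*, 1997.

## Appendix A: Proof of Lemma 2.1

We use the following theorem of [4]. If $\chi$ is a sentence of the clique-guarded fragment, $q$ is a union of Boolean conjunctive queries, and $\chi\wedge\neg q$ is satisfiable, then $\chi\wedge\neg q$ has a finite model.

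Let a $\mathrm{CGN}$-formula $\varphi$ have an infinite model. Replace its free variables by constants. Remove the constants by a translation in which $K_0$ is their set of values and $|K_1|=1$. Translations preserve $\mathrm{CGN}$ up to equivalence (Appendix B). So we may assume that $\varphi$ is a constant-free sentence.

A *clique* is a tuple whose entries are pairwise equal or adjacent in the original vocabulary. For each subformula $\psi(\bar z)$, introduce predicates $T_\psi$ and $F_\psi$, of any required arity. They are intended to hold on the cliques where $\psi$ is true and false, respectively. For closed $\psi$, replace them by their truth values in the given model.

Let $\chi$ say that on cliques exactly one of $T_\psi,F_\psi$ holds, and that these predicates respect atoms and Boolean connectives. For each basic $\psi=\exists\bar y\bigwedge_i\varphi_i$, let $\chi$ also say that $T_\psi(\bar z)$ implies $\exists\bar y\,W_\psi(\bar z,\bar y)$. Here the new predicate $W_\psi$ is required to imply the atomic conjuncts and all the $T_{\varphi_i}$. The sentence $\chi$ is clique-guarded.

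Let $q$ be the union, over basic $\psi$, of the queries $\exists\bar z\exists\bar y\,(F_\psi(\bar z)\wedge\bigwedge_iT_{\varphi_i})$. The given model expands to a model of $\chi\wedge\neg q$, so there is a finite one.

In it, $T_\psi$ agrees with $\psi$ on cliques, by induction on $\psi$. For the basic case, observe that if $\bar z$ is a clique and the atomic conjuncts hold, then the arguments of each $\varphi_i$ form a clique. One direction then follows from $W_\psi$, and the other from $\neg q$. Hence $\varphi$ holds. ∎

## Appendix B: Proof of Proposition 6.1

For $\mathrm{CGN}$, conditions 1–3 of Definition 3.1 follow from the definition. Translating a basic formula gives a disjunction of basic formulae. Indeed, an atom linking two surviving variables either becomes an atom linking them or becomes false.

For $\mathrm{FOC}^2$, we use the following presentation. *Star formulae* are built from atoms by Boolean connectives and one further rule. If $\varphi$ is a Boolean combination of equalities and of star formulae that each have at most one free variable besides $x$, and $x\notin\bar y$, then $\exists\bar y\,\varphi$ is a star formula.

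Counting quantifiers can be written in this form. Conversely, the truth of $\exists\bar y\,\varphi$ is determined by three things: the equalities among its free variables, the truth values of the constituent formulae at pairs $(x,z)$ with $z$ free, and the number of elements realising each combination of these truth values with $x$, counted up to the number of variables. By induction, all of this is expressible in $\mathrm{FOC}^2$. Star formulae are closed under subformulae, and conditions 2–4 preserve the displayed form up to equivalence.

Finally, $\mathrm{FOC}^2$ does not reduce to $\mathrm{CGN}$, since it lacks the finite model property. Suppose $\mathrm{CGN}$ reduced to $\mathrm{FOC}^2$. Then the conjunction of $(\dagger)$ with the functionality of $s$ would reduce to $\mathrm{FOC}^2$ as well. The reduction in the proof of Lemma 3.3 would then decide the tiling problem. ∎
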